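\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\rr}{\mathbb R}
\newcommand{\RS}{\mathcal R}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Topological Universality of 4-Polytopes and Order Types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every nonempty set defined by integer polynomial equations and strict inequalities is homeomorphic to the realization space, modulo projective transformations, of a 4-dimensional polytope, and also to that of a planar order type. The homeomorphisms are rational in both directions. The universality theorems of Mn\"ev and Richter-Gebert reach such sets only up to stable equivalence, which preserves neither dimension nor compactness. Since every realization space is itself a set of this form, our results determine exactly which spaces occur. They include all closed smooth manifolds. The polytope is a product of two polygons with disjoint caps cut off. The order type comes from a von Staudt construction whose intermediate values are hidden by random offsets.
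\end{abstract}

\section{Introduction}\label{secIntro}

A \emph{realization} of a convex $d$-polytope $Q$ is a polytope with the same labeled face lattice. We use homogeneous coordinates, so a realization is a pointed cone in $\rr^{d+1}$, given by one linear form for each facet. Two realizations are \emph{projectively equivalent} if they differ by an invertible linear map and positive rescalings of the forms. The \emph{realization space} is
\[\RS(Q):=\{\text{realizations of }Q\}\,/\,\text{projective equivalence},\]
with the quotient topology. Similarly, the \emph{order type} $\chi$ of a finite set of points in the plane, not all collinear, records the sign of $\det(p_i,p_j,p_k)$ for each triple of points, written as vectors in $\rr^3$. Its realization space $\RS(\chi)$ consists of all lists of vectors with these signs, modulo linear maps of positive determinant and positive rescalings of the vectors. Which spaces arise in this way?

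Call a subset of $\rr^n$ \emph{primary} if it is defined by a finite conjunction of conditions $f=0$ and $g>0$, where the polynomials have integer coefficients. Every realization space is homeomorphic to a primary set. For 3-polytopes the realization spaces are contractible, by work going back to Steinitz (see \cite{RG}). In contrast, Mn\"ev \cite{Mnev} showed that every primary set is \emph{stably equivalent} to the realization space of an order type, and to that of a polytope of some large dimension. Richter-Gebert \cite{RG} then brought the dimension down to four. These theorems are the model for much of the theory of $\exists\rr$-completeness.

Stable equivalence allows the construction to add free parameters. It is meant to preserve the homotopy type, although its definition is delicate and has needed repair \cite{Verkama}. It does not distinguish a circle from a cylinder, and a compact set is stably equivalent to non-compact ones. The scheme-theoretic form of Mn\"ev's theorem \cite{LV} also adds free parameters. Kapovich and Millson \cite{KM} obtain isomorphisms for point-line arrangements, but in a model that prescribes incidences only and permits additional ones. For polytopes, the closest results without free parameters are those of Adiprasito and Ziegler \cite{AZ} and Adiprasito and Padrol \cite{AP}. They treat the case of a single algebraic point, using polytopes of high dimension.

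For the art gallery problem, the corresponding gap has been closed. Bertschinger et al.\ \cite{BEMSW} proved universality up to homotopy, and Stade and Tucker-Foltz \cite{STF} strengthened this to homeomorphism. (See also \cite{DHM} for nested polytopes.) Stade and Tucker-Foltz end by asking whether other $\exists\rr$-hard problems are universal in this stronger sense. We show that the two classical ones are.

\begin{theorem}\label{thmPolytope}
For every primary set $S\neq\emptyset$, there is a $4$-polytope $Q$ such that $\RS(Q)$ is homeomorphic to $S$.
\end{theorem}

\begin{theorem}\label{thmOrder}
For every primary set $S\neq\emptyset$, there is a planar order type $\chi$ such that $\RS(\chi)$ is homeomorphic to $S$.
\end{theorem}

In both theorems, the homeomorphism and its inverse are given by rational functions with rational coefficients. On the topological side, the answer to the question above is now complete.

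\begin{corollary}\label{corClass}
Fix $d\ge4$. For a nonempty topological space $X$, the following are equivalent.
\begin{itemize}
\item $X$ is homeomorphic to the realization space of a $d$-polytope.
\item $X$ is homeomorphic to the realization space of a planar order type.
\item $X$ is homeomorphic to the solution set of finitely many real polynomial equations and strict inequalities.
\end{itemize}
\end{corollary}

By the Nash--Tognoli theorem \cite[Chapter 14]{BCR}, every closed smooth manifold is diffeomorphic to a real algebraic set, so every such manifold occurs. For example, there is a 4-polytope whose realizations form a Klein bottle. On the other hand, a closed interval does not occur, although it does for art galleries. This is because the link of a point in a real algebraic set has even Euler characteristic \cite{Sullivan}.

Each theorem needs its own way of avoiding free parameters.
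\begin{itemize}
\item Richter-Gebert glues many small polytopes together, and each gluing has projective freedom. We instead cut disjoint caps off a single product of two polygons. Each cutting hyperplane passes through more vertices than are needed to determine it, so it imposes equations and adds no freedom. The plan of one room, separate cuts and copied variables follows \cite{STF}. The source of the surplus incidences is adapted, in polar form, from Nevo, Santos and Wilson \cite{NSW}, who add vertices to the join of two paths to obtain 4-polytopes with many non-simplicial facets.
\item In an order type, every triple imposes a condition, including the triples we did not intend. The usual remedy is to leave auxiliary points free and generic. We instead fix all of them, and split the computation into random shares so that the unintended triples cannot detect the input. This is borrowed from the private circuits of Ishai, Sahai and Wagner \cite{ISW}.
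\end{itemize}

Section \ref{secPolytope} gives a normal form for primary sets and proves Theorem \ref{thmPolytope}. Section \ref{secOrder} uses the same normal form to prove Theorem \ref{thmOrder}.

\section{Construction for polytopes}\label{secPolytope}

We first reduce to three kinds of equations. We then describe the polytope to be cut, introduce the gadgets one at a time, and show how to place them so that they do not interfere.

\subsection{Primary sets}

We start with two known facts. Together with Theorems \ref{thmPolytope} and \ref{thmOrder} they give Corollary \ref{corClass}, since taking a pyramid raises the dimension of a polytope without changing its realization space.

First, every realization space is homeomorphic to a primary set. For a $d$-polytope, evaluate the facet forms at the vertices. This identifies $\RS(Q)$ with the nonnegative matrices of rank at most $d+1$ having the prescribed zero pattern, modulo positive scalings of rows and columns \cite{GMTW}. Setting the entries on a spanning forest of the support to $1$ removes the scalings. For an order type, send a positively oriented triple to the standard basis. The signs of all coordinates are then prescribed, and the scalings are removed in the same way.

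Second, real coefficients give no new homeomorphism types. Regard the coefficients as parameters. Hardt's triviality theorem \cite[Theorem 9.3.2]{BCR} partitions the parameter space into finitely many semi-algebraic pieces, defined over the real algebraic numbers, on each of which the homeomorphism type is constant. Each nonempty piece contains an algebraic point. An algebraic coefficient can then be replaced by a variable, constrained by its minimal polynomial and an isolating interval.

The following normal form is in the spirit of Shor \cite{Shor}, and uses a scaling step as in Abrahamsen, Adamaszek and Miltzow \cite{AAM}. The shape of the last equation is chosen to suit our gadgets.

\begin{lemma}\label{lemNormal}
Every nonempty primary set is homeomorphic, by maps that are rational over $\mathbb Q$ in both directions, to the set of positive solutions of a system of equations of the forms
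\begin{gather}
x_i+x_j=1,\label{eqC}\\
x_i+x_j=x_k,\label{eqA}\\
3(8+x_i)^2-4(7+x_j)^2+(2+x_k)^2=0,\label{eqQ}
\end{gather}
in which every variable occurs in an equation of type \eqref{eqC}. In particular, all variables lie in $(0,1)$.
\end{lemma}

\begin{proof}
The map $u\mapsto(v,w)=(u,1)/(1+|u|^2)$ takes $\rr^n$ onto the bounded set $\{|v|^2+w^2=w,\ w>0\}$, with inverse $u=v/w$. Clearing denominators, we may therefore assume $S$ is bounded. After an integer translation, all its coordinates are positive. For each inequality $g>0$, add a coordinate equal to $g$. Now $S$ is the set of positive solutions of a system of equations.

Write each equation as $f^+=f^-$, where both sides have nonnegative integer coefficients and positive constant terms. Evaluate both sides from $1$ and the coordinates by additions and multiplications, and introduce a variable for each intermediate result, using the same variable for the two final results. Replace each product $c=ab$ by $(a+b)^2=(a^2+b^2)+(c+c)$, again naming the intermediate results. All equations now have the form $y_i=1$, $y_i+y_j=y_k$ or $y_i^2=y_j$. Each variable is a positive polynomial function on $S$, bounded by some $K\ge1$.

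Choose $\varepsilon=2^{-p}$ with $13K\varepsilon<1$, and put $x_i=\varepsilon y_i$. Additions are unchanged. The equation $v+v=1$ produces $1/2$, and $v+v=u$ halves $u$, so $x_i=\varepsilon$ can be expressed. The equation $y_i^2=y_j$ becomes $x_i^2=z$, where $z=\varepsilon x_j$ is obtained by halving. Since
\[3(8+10x+3z)^2-4(7+9x+3z)^2+(2+6x+3z)^2=12(x^2-z),\]
this is an equation of type \eqref{eqQ} in the three quantities $10x_i+3z$, $9x_i+3z$ and $6x_i+3z$. These are computed by additions whose results stay in $(0,1)$. Finally, add a variable $1-x$ for each variable $x$.
\end{proof}

From now on, $S\subseteq(0,1)^n$ is given by such a system, with $m$ equations.

\subsection{The room and its cuts}

Let $\pi(s):=(s,s^2)$. Fix integers $M$ and $N$. The \emph{columns} are a finite subset of $[1,M]$ that includes $1,2,\dots,M$, and the \emph{rows} are $1,2,\dots,N$. Let $A$ be the unbounded convex polygon whose vertices are $\pi(s)$ for all columns $s$, and whose two unbounded edges have directions
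\[w_-:=\pi(0)-\pi(1)\qquad\text{and}\qquad w_+:=\pi(M+1)-\pi(M).\]
Define $B$ from the rows in the same way.

The \emph{room} is the projective closure of $A\times B\subseteq\rr^4$. Its homogenization is a pointed cone in $\rr^5$, so it is a 4-polytope. Its finite vertices are the points $(\pi(s),\pi(t))$ for columns $s$ and rows $t$, which we identify with the \emph{grid points} $(s,t)$. Two grid points joined by an edge of the room are at distance at most $1$ in the $(s,t)$-plane. There are also four vertices at infinity, two from $A$ and two from $B$. The facets of the room, or \emph{walls}, are $e\times B$ for the edges $e$ of $A$, $A\times f$ for the edges $f$ of $B$, and the tetrahedron at infinity.

A \emph{cut} is a function
\[h(s,t)=\alpha(s-s_0)^2+\beta(t-t_0)^2-\gamma\qquad(\alpha,\beta,\gamma>0).\]
It is an affine function of $(s,s^2,t,t^2)$, so the inequality $h\ge0$ defines a half-space of $\rr^4$. The \emph{ellipse} of the cut is the region $\{h\le0\}$ of the $(s,t)$-plane. The values of the cut at the vertices $w_-$ and $w_+$ are
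\begin{equation}\label{eqInfinity}
\alpha(2s_0-1)\qquad\text{and}\qquad\alpha(2M+1-2s_0),
\end{equation}
and similarly for $B$. A family of cuts is \emph{admissible} if:
\begin{enumerate}
\item[(a)] any two ellipses are at distance greater than $1$;
\item[(b)] each ellipse has a grid point in its interior, but contains no entire row or column of grid points;
\item[(c)] at each vertex at infinity, no cut is negative and at most one is zero.
\end{enumerate}

\begin{lemma}\label{lemType}
Let $Q$ be the part of the room where all cuts of an admissible family are nonnegative. Then $Q$ is a 4-polytope with one facet for each wall and one for each cut. Every row and every column has a grid point outside all ellipses. Every vertex of the room at which some cut vanishes is a vertex of $Q$. The face lattice of $Q$ is determined by that of the room and the signs of the cuts at its vertices.
\end{lemma}

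\begin{proof}
View the room as a bounded polytope by slicing its cone. We claim that no point $z$ of the room has $h(z)\le0$ and $h'(z)\le0$ for two different cuts. By (a) and (c), no vertex does. If some point does, minimize $h'$ over the slice $\{h=h(z)\}$ of the room. The minimum is attained at a vertex of the slice, so we may assume $z$ is interior to an edge $uv$ of the room. Say $h(u)\le0$. Then $h'(u)>0$, so $h'(v)<0$, so $h(v)>0$, so $h(u)<0$. By (c), both $u$ and $v$ are grid points, and this contradicts (a).

Thus, wherever one cut vanishes in the room, all others are positive. It follows that the vertices of $Q$ are the vertices of the room at which no cut is negative, together with one point for each edge $uv$ and cut $h$ such that $h(u)<0<h(v)$. The signs determine which walls and cuts contain each of these points, so they determine the face lattice.

If a row or column were covered by ellipses, then by (a) it would be covered by one, contradicting (b). Near an uncovered grid point, $Q$ agrees with the room. Hence $Q$ is 4-dimensional and all finite walls give facets. The wall at infinity is intact by (c). By (b), each cutting hyperplane meets the interior of the room, so by the claim it gives a facet as well.
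\end{proof}

The wall at infinity forces every realization to come from a product.

\begin{lemma}\label{lemProduct}
Every realization of $Q$ is projectively equivalent to one with the following form. Its walls bound a product $A'\times B'$ of unbounded convex polygons with the same combinatorial structure as $A$ and $B$, including the vertices at infinity. Write $a_s$ and $b_t$ for their vertices. Each cut $h$ becomes an inequality $\varphi(p)+\psi(q)\ge0$ for $(p,q)\in\rr^2\times\rr^2$, where $\varphi$ and $\psi$ are nonconstant affine functions, and for every grid point $(s,t)$,
\[h(s,t)=0\quad\Longrightarrow\quad\varphi(a_s)+\psi(b_t)=0.\]
\end{lemma}

\begin{proof}
The four vertices of the tetrahedral wall are linearly independent in every realization. Choose coordinates $(p,q,\tau)\in\rr^2\times\rr^2\times\rr$ in which this wall is given by $\tau\ge0$, the two vertices from $A$ span the $p$-plane, and the two from $B$ span the $q$-plane. Each wall $e\times B$ contains the last two, so its form involves only $(p,\tau)$.

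Let $s$ be a column, with incident edges $e$ and $e'$. By Lemma \ref{lemType}, some grid point $(s,t)$ is a vertex of $Q$. In the realization this vertex has $\tau>0$. The forms of $e$ and $e'$ vanish on it, and the forms of all other edges of $A$ are positive. These two forms are not proportional, so at $\tau=1$ their lines meet in a single point $a_s$, which satisfies the other edge inequalities strictly. The two vertices at infinity behave in the same way. Hence the forms define a polygon $A'$ as claimed, and the same argument gives $B'$.

If $h(s,t)=0$, then $(s,t)$ is a vertex of $Q$ lying on the cut. Its four walls place it at $(a_s,b_t)$, which proves the implication. If $\varphi$ were constant, the cut would contain both vertices at infinity of $A$. This is impossible, as the two values in \eqref{eqInfinity} have positive sum. The same holds for $\psi$.
\end{proof}

In the lemmas that follow, the gadgets belong to an admissible family, and realizations are taken in the form of Lemma \ref{lemProduct}. We are still free to apply an invertible affine map to each of the two planes.

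\subsection{Parallel gadgets}

Let $u<v<v'<u'$ be columns such that
\[u+u'=v+v'\qquad\text{and}\qquad v'-v\le\tfrac12(u'-u).\]
Write $u,u'=c\mp R$ and $v,v'=c\mp\rho$. For a row $1<t_0<N$, the \emph{parallel gadget} on $(u,v,v',u')$ at row $t_0$ is the cut
\[h(s,t):=(s-c)^2-R^2+(R^2-\rho^2)(t-t_0)^2.\]
Its ellipse lies in the region $u\le s\le u'$, $|t-t_0|<2$, because $3R^2>4\rho^2$. On the three rows that the ellipse meets, the signs are
\[
\begin{array}{c|ccccccccc}
 & &u& &v& &v'& &u'& \\ \hline
t_0\pm1&+&+&+&0&-&0&+&+&+\\
t_0&+&0&-&-&-&-&-&0&+
\end{array}
\]
so they depend only on the order of the columns. Exchanging the roles of $s$ and $t$ gives parallel gadgets on four rows. We use those only where all nearby columns are integers.

\begin{lemma}\label{lemParallel}
In any realization, a parallel gadget on $(u,v,v',u')$ forces the chords $a_ua_{u'}$ and $a_va_{v'}$ to be parallel.
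\end{lemma}

\begin{proof}
We have $\varphi(a_u)=\varphi(a_{u'})=-\psi(b_{t_0})$ and $\varphi(a_v)=\varphi(a_{v'})=-\psi(b_{t_0+1})$, and $\varphi$ is nonconstant.
\end{proof}

The chord from $\pi(u)$ to $\pi(u')$ has slope $u+u'$. So once the vertices are known to lie on the parabola, this gadget performs addition.

\subsection{Calibration gadgets}

We next force all integer vertices into their intended positions. Let $T(k):=k(k-1)/2$. Then $T(k)=T(1-k)$, and $T$ takes the values $0,1,3,6,10$ at $k=1,\dots,5$. For integers $i$ and $j$, define the cuts
\begin{align*}
h^1_{i,j}(s,t)&:=T(s-i)+T(t-j)-6,\\
h^2_{i,j}(s,t)&:=2T(s-i)+T(t-j)-12.
\end{align*}
Both ellipses are centered at $(i+\frac12,j+\frac12)$. The first is a disk of radius less than $4$, and the second has horizontal and vertical semi-axes less than $4$ and $5$. In the coordinates $(s-i,t-j)$, their zeros include
\begin{align*}
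h^1:&\quad(0,4),\ (1,4),\ (3,3),\ (4,1),\ (4,0),\\
h^2:&\quad(-1,5),\ (2,5),\ (3,4),\ (4,1),\ (4,0).
\end{align*}
The \emph{calibration gadgets} are the following cuts.
\begin{enumerate}
\item[(i)] Parallel gadgets on all quadruples of integer columns of the forms $(i-1,i,i+1,i+2)$ and $(i-1,i,i+2,i+3)$, and likewise for rows.
\item[(ii)] One cut $h^1_{i,j}$ and one cut $h^2_{i',j'}$, placed away from the boundary of the grid.
\item[(iii)] Four \emph{end cuts} of the forms $h^1_{0,j}$, $h^1_{M,j}$, $h^1_{i,0}$ and $h^1_{i,N}$, placed away from the corners.
\end{enumerate}
The cuts in (ii) and (iii) are placed where all nearby columns are integers. By \eqref{eqInfinity}, each end cut vanishes at exactly one vertex at infinity, and these four vertices are different.

\begin{lemma}\label{lemCalibrate}
Suppose the calibration gadgets are present. Then any realization can be normalized, by affine maps of the two planes, so that $a_i=\pi(i)$ for every integer column $i$ and $b_j=\pi(j)$ for every row $j$. The unbounded edges of $A'$ and $B'$ then lie on the same lines as those of $A$ and $B$.
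\end{lemma}

\begin{proof}
Let $d_i:=a_{i+1}-a_i$. No three vertices of $A'$ are collinear, so $d_i$ and $d_{i+1}$ are independent. The first kind of quadruple in (i) gives $d_{i-1}+d_{i+1}=\kappa_id_i$ for some scalar $\kappa_i$. The second kind says that
\[d_{i-1}+d_i+d_{i+1}+d_{i+2}=\kappa_id_i+\kappa_{i+1}d_{i+1}\]
is parallel to $d_i+d_{i+1}$. Hence all $\kappa_i$ equal a single number $\kappa$. Let $\lambda$ be the corresponding number for $B'$. We will show that $\kappa=\lambda=2$.

Consider either cut in (ii), and call its position $(i,j)$. The zeros $(4,0)$ and $(4,1)$ give $\psi(b_j)=\psi(b_{j+1})$. We also have $\varphi(a_i)=\varphi(a_{i+1})$. For $h^1$ this follows from the zeros $(0,4)$ and $(1,4)$. For $h^2$ it follows from $(-1,5)$ and $(2,5)$, since $a_{i-1}a_{i+2}$ is parallel to $a_ia_{i+1}$. By the recurrence, the successive increments of $\varphi$ along $a_{i+1},\dots,a_{i+5}$ and of $\psi$ along $b_{j+1},\dots,b_{j+5}$ are
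\[\mu\cdot(1,\ \kappa,\ \kappa^2-1,\ \kappa^3-2\kappa)\qquad\text{and}\qquad\nu\cdot(1,\ \lambda,\ \lambda^2-1,\ \lambda^3-2\lambda),\]
where $\mu$ and $\nu$ are nonzero and depend on the cut. By convexity, the distance from the line of the edge $a_ia_{i+1}$ increases strictly as we follow the boundary of $A'$ from $a_{i+1}$ to infinity. So $\kappa>0$ and $\kappa^2>1$, that is, $\kappa>1$. Likewise $\lambda>1$.

The zeros $(1,4)$, $(3,3)$, $(4,1)$ of $h^1$ give
\[\mu(1+\kappa)=\nu(\lambda^2-1),\qquad\mu(\kappa^2-1)=\nu(1+\lambda),\]
so $(\kappa-1)(\lambda-1)=1$. The zeros $(2,5)$, $(3,4)$, $(4,1)$ of $h^2$ give
\[\mu\kappa=\nu(\lambda^3-2\lambda),\qquad\mu(\kappa^2-1)=\nu(\lambda+\lambda^2),\]
so $\kappa(1+\lambda)=(\kappa^2-1)(\lambda^2-2)$. Substituting $\kappa=1+z$ and $\lambda=1+1/z$, with $z>0$, we obtain
\[0=(1+z)(2z+1)-(z+2)(1+2z-z^2)=(z-1)(z^2+3z+1).\]
Therefore $z=1$ and $\kappa=\lambda=2$.

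The second differences of $a_i$ are thus constant, so $a_i$ is a quadratic function of $i$. As these points are not collinear, an invertible affine map takes each $a_i$ to $\pi(i)$. The same holds for $B'$.

It remains to fix the unbounded edges. We use the following observation, which holds because no three points of a parabola are collinear.
\begin{quote}
$(*)$\quad Four distinct grid points that occupy exactly three columns, or exactly three rows, are affinely independent in $\rr^4$.
\end{quote}
The end cut $h^1_{0,j}$ vanishes at $(1,j+4)$, $(3,j+3)$, $(4,j+1)$ and $(4,j)$. These points are now in their original positions, so by $(*)$ its hyperplane is unchanged. The hyperplane contains the direction of the first edge of $A'$, and it contains only one direction of the $p$-plane up to sign. So that edge lies on the line through $\pi(1)$ with direction $w_-$. The other three ends are symmetric.
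\end{proof}

We call a realization \emph{calibrated} if it is normalized as in Lemma \ref{lemCalibrate}.

\subsection{Copying gadgets}

A variable $x\in(0,1)$ is represented by a column $c+x$, where $c$ is an integer. Suppose $c+x$ and $c'+x$ are two such columns, away from the ends of the grid, with $D:=c'-c\ge10$ and $c'+D\le M$. The \emph{copying gadget} between them consists of the three parallel gadgets on
\[(c+x,\ k,\ c'+x,\ k+D),\qquad k\in\{c'-1,\,c'-2,\,c'-3\}.\]
These quadruples are allowed. The two sums agree, the inner columns are less than $4$ apart, and the outer ones are more than $16$ apart. Besides copying the value, the gadget forces both vertices onto the parabola.

\begin{lemma}\label{lemCopy}
In a calibrated realization, the two vertices joined by a copying gadget are $\pi(c+x')$ and $\pi(c'+x')$ for some $x'\in(0,1)$.
\end{lemma}

\begin{proof}
Write the vertices as $(\sigma,\sigma^2+\eta)$ and $(\sigma',\sigma'^2+\eta')$. By convexity, the first lies strictly below the line $\pi(c)\pi(c+1)$ and strictly above the lines $\pi(c-1)\pi(c)$ and $\pi(c+1)\pi(c+2)$. Hence $c<\sigma<c+1$. Likewise $c'<\sigma'<c'+1$.

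The slope from $(\sigma,\sigma^2+\eta)$ to $\pi(k)$ is $k+\sigma-\eta/(k-\sigma)$. By Lemma \ref{lemParallel},
\[(D+\sigma-\sigma')-\frac{\eta}{k+D-\sigma}+\frac{\eta'}{k-\sigma'}=0\]
for three values of $k$. Clearing denominators gives a polynomial of degree at most two in $k$, which must vanish identically. Its leading coefficient gives $\sigma'=\sigma+D$. What remains is the identity
\[\eta\,(k-\sigma-D)=\eta'\,(k-\sigma+D).\]
Thus $\eta=\eta'$ and $2D\eta=0$. Take $x'=\sigma-c$.
\end{proof}

\subsection{Equation gadgets}

Let $x\in S$. Each equation receives an integer base point $c$, some new columns, and one cut.

For an equation $x_i+x_j=x_k$, we use the parallel gadget on
\[(c+x_i,\ \ c+10+x_k,\ \ c+20,\ \ c+30+x_j).\]
For an equation $x_i+x_j=1$, we do the same with $1$ in place of $x_k$.

For an equation of type \eqref{eqQ}, put $R_0:=8+x_i$, $R_1:=7+x_j$ and $R_2:=2+x_k$. For each variable $x_l$, let $\bar x_l$ be a variable such that $x_l+\bar x_l=1$ is in the system. We add the six columns
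\[c-9+\bar x_i,\quad c-8+\bar x_j,\quad c-3+\bar x_k,\quad c+2+x_k,\quad c+7+x_j,\quad c+8+x_i,\]
which are the numbers $c\pm R_0$, $c\pm R_1$ and $c\pm R_2$. For a row $t_0$ with $3\le t_0\le N-2$, the cut is
\[h(s,t):=(s-c)^2-R_0^2+(R_0^2-R_1^2)(t-t_0)^2.\]
The equation says $3R_0^2-4R_1^2+R_2^2=0$, so
\[h(s,t_0\pm l)=(s-c)^2-R_l^2\qquad(l=0,1,2).\]
Moreover $R_0^2-R_1^2=(R_0^2-R_2^2)/4>13$ and $R_0^2<81$, so $h>0$ when $|t-t_0|\ge3$. Once again, the signs depend only on the order of the columns.

We call each non-integer column introduced here an \emph{occurrence} of the variable appearing in its formula.

\begin{lemma}\label{lemEquation}
Consider a calibrated realization and a vector $x'\in(0,1)^n$. Suppose that every occurrence $c'+x_l$ is realized by the vertex $\pi(c'+x'_l)$. Then $x'\in S$.
\end{lemma}

\begin{proof}
The equations of types \eqref{eqC} and \eqref{eqA} hold by Lemma \ref{lemParallel} and the formula for the slope of a chord. Consequently, the six columns for an equation of type \eqref{eqQ} are realized at $\pi(c\pm R'_l)$, where $R'_l$ is computed from $x'$. The function $\varphi(\pi(s))+\psi(\pi(t))$ is the sum of a polynomial in $s$ and a polynomial in $t$, each nonconstant and of degree at most two. It vanishes at $(c\pm R'_l,t_0\pm l)$ for $l=0,1,2$ and all choices of signs. By this symmetry it has the form $\alpha(s-c)^2+\beta(t-t_0)^2-\gamma$ with $\alpha\ne0$. Thus
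\[\alpha R_l'^2+\beta l^2=\gamma\qquad(l=0,1,2).\]
Combining these with coefficients $3,-4,1$ gives $3R_0'^2-4R_1'^2+R_2'^2=0$.
\end{proof}

\subsection{Constructing the polytope}

\begin{proof}[Proof of Theorem \ref{thmPolytope}]
We define a polytope $Q(x)$ for each $x\in S$. Assign the base points $1000+100k$, for $k=1,\dots,n+m$, first to the variables and then to the equations. Put $M:=2200+200(n+m)$. A variable $x_i$ with base point $c_i$ receives the \emph{main column} $c_i+x_i$. Each equation receives its gadget, and each occurrence is joined to the main column of its variable by a copying gadget. Every variable has at least one occurrence. Finally, we include the calibration gadgets. There is at most one non-integer column between any two consecutive integers, so the order of the columns does not depend on $x$.

We must position the cuts. Call a cut \emph{vertical} if it is a parallel gadget on rows or one of the end cuts $h^1_{i,0}$ and $h^1_{i,N}$. Call the other cuts \emph{horizontal}. We are free to choose the row of each horizontal cut and the column of each vertical cut. The two cuts in (ii) are put in column $100$.

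Number the horizontal cuts $1,\dots,L$. Put cut $l$ at row $100l$, and set $N:=100(L+1)$. Each of these ellipses lies within distance $6$ of its row, so they are far apart. Each one either has width less than $8$ and does not depend on $x$, or lies in the half-plane $s>1000$ for all $x$.

Place the vertical cuts one at a time, each at one of the $49$ columns $20,40,\dots,980$. Such an ellipse has height less than $8$ and lies within distance $5$ of its column. Its vertical range comes within distance $1$ of the ranges of at most $30$ other vertical cuts, and each of these rules out at most one column. It also comes that close to the range of at most one horizontal cut, which rules out at most two columns. So a column is always available, and it can be chosen independently of $x$.

This establishes (a), and (b) is clear from the descriptions of the cuts. Condition (c) follows from \eqref{eqInfinity}, since every cut other than the four end cuts is centered in $[1,M]\times[1,N]$. The signs of all cuts at all vertices of the room are independent of $x$. By Lemma \ref{lemType}, the polytopes $Q(x)$ are therefore realizations of a single 4-polytope $Q$. Their facet inequalities are polynomials in $x$ with rational coefficients.

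Conversely, take any realization of $Q$. By Lemmas \ref{lemProduct} and \ref{lemCalibrate}, we may assume it is calibrated. By Lemma \ref{lemCopy}, the main column of $x_i$ is realized at $\pi(c_i+x'_i)$ for some $x'_i\in(0,1)$, and all occurrences of $x_i$ carry this same value. By Lemma \ref{lemEquation}, $x'\in S$. The realization now has the same grid points and the same walls as $Q(x')$. Each cut vanishes at four grid points as in $(*)$: for a parallel or equation gadget on columns, take two zeros in row $t_0$ and one in each adjacent row; for $h^1$ and $h^2$, take the last four zeros listed, or their mirror images; the remaining cases are transposes. So the cutting hyperplanes also agree with those of $Q(x')$. Each facet misses some surviving grid point, so the half-spaces agree too. The realization is therefore $Q(x')$.

Finally, we recover $x$ from the realization. In $Q(x)$, the lines from $a_1$ to $a_2$, $a_3$, $a_4$ and $a_{c_i+x_i}$ have slopes $3$, $4$, $5$ and $1+c_i+x_i$. So $x_i$ is a fixed fractional linear function of their cross-ratio. This is also the cross-ratio of the four hyperplanes spanned by the ridge over $a_1$ and the ridges over these four vertices. It is a projective invariant, and a continuous rational function of the facet forms. Hence $x\mapsto Q(x)$ induces a homeomorphism $S\to\RS(Q)$ that is rational in both directions.
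\end{proof}

The numbers of rows, columns and cuts are all $O(n+m)$, so $Q$ has $O(n+m)$ facets.

\section{Randomized construction for order types}\label{secOrder}

Von Staudt's classical constructions express arithmetic by collinear triples, and need no free parameters. The difficulty is that some other triple may change its orientation as $x$ ranges over $S$, in which case the order type captures only part of $S$. We prevent this by moving $S$ to a random location that no such triple can detect. The following estimate makes that useful.

\begin{lemma}\label{lemBox}
Fix $k$, $D$ and $C>0$. Let $\Delta$ be a nonzero real polynomial of degree at most $D$ in $k$ variables. Choose the coordinates of $\omega$ independently and uniformly from sets of at least $H$ consecutive integers. Then the probability that $\Delta$ has a zero within distance $C$ of $\omega$ is $O(1/H)$, where the constant depends only on $k$, $D$ and $C$.
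\end{lemma}

\begin{proof}
Put $L:=2kC$. Let $G$ be $\Delta$ or one of its nonzero iterated partial derivatives, and fix an index $i$. Substitute all coordinates of $\omega$ except $\omega_i$ into $G$. By the Schwartz--Zippel lemma, the resulting univariate polynomial is nonzero except with probability at most $D/H$. If it is nonzero, then except with probability $O(1/H)$, the number $\omega_i$ is at distance at least $DL$ from all its complex roots. In that case $G(\omega)\ne0$, and the logarithmic derivative gives $|\partial_iG(\omega)|\le|G(\omega)|/L$.

With probability $1-O(1/H)$, this holds for all $G$ and $i$ at once. Then $\Delta(\omega)\neq0$, and every partial derivative of order $j$ has absolute value at most $L^{-j}|\Delta(\omega)|$ at $\omega$. For $|\omega'-\omega|\le C$, Taylor's formula gives
\[|\Delta(\omega')-\Delta(\omega)|\le(e^{kC/L}-1)\,|\Delta(\omega)|<|\Delta(\omega)|.\qedhere\]
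\end{proof}

\begin{proof}[Proof of Theorem \ref{thmOrder}]
By Lemma \ref{lemNormal}, we may assume
\[S=\{x\in\rr^n\mid f_1(x)=\dots=f_m(x)=0,\ x_1>0,\dots,x_n>0\}\subseteq(0,1)^n,\]
where each $f_j$ is an integer polynomial of degree at most two. Let $H$ be a large integer. All implicit constants below depend only on this system.

\medskip\noindent\emph{Offsets and markers.}
For each $i\le n$, choose independent uniformly random integers
\[r_i,a_i,b_i\in[H,2H],\qquad\xi_{ik}\in[2kH,(2k+1)H]\quad(k=1,2,3).\]
Let $\omega$ be the vector of all these choices, and put $X:=r+x$. The three \emph{markers} of $x_i$ are the points
\[(\xi_{i1},\ a_i\xi_{i1}+b_i),\qquad(\xi_{i2},\ a_i\xi_{i2}+b_i),\qquad(\xi_{i3},\ a_i\xi_{i3}+b_i+x_i).\]
Their determinant is $(\xi_{i2}-\xi_{i1})x_i$, so they are positively oriented exactly when $x_i>0$. However, five of their six coordinates do not suffice to detect this.
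\begin{quote}
$(**)$\quad Let $0<x_i<1$, and omit one of the six coordinates. There are real numbers $a',b',\xi'_1,\xi'_2,\xi'_3$ within $O(1)$ of $a_i,b_i,\xi_{i1},\xi_{i2},\xi_{i3}$ such that the three collinear points $(\xi'_k,a'\xi'_k+b')$ agree with the markers in the other five coordinates.
\end{quote}
To see this, let $a'$ and $b'$ be the slope and intercept of the line through the two markers that keep both coordinates. Then $|a'-a_i|\le1/H$ and $|b'-b_i|\le7$. The third marker is at vertical distance $O(1)$ from this line, whose slope is at least $1$. So it can be moved onto the line by changing the omitted coordinate by $O(1)$.

\medskip\noindent\emph{Shares.}
The \emph{targets} are the $6n$ marker coordinates and the $m$ quantities $f_j(x)$. Substituting $x=X-r$, we regard each target as a polynomial $F(X)$ of degree at most two, possibly constant. Its coefficients are integers of size $O(H^2)$ that depend on $\omega$. Independently for each target, write
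\[F=g_1+g_2+g_3+g_4,\]
where $g_1,g_2,g_3$ are polynomials of degree at most two whose coefficients are independent uniformly random integers in $[-H^3,H^3]$, and $g_4$ is the remainder. We call these the \emph{shares} of $F$.

Suppose we omit one prescribed share of each target. Then the joint distribution of $\omega$ and the retained shares is within total variation distance $O(1/H)$ of a distribution in which $\omega$ is unchanged and independent of the retained shares. Indeed, if $g_4$ is omitted, the other three are already independent of $\omega$. If $g_k$ is omitted for some $k\le3$, then, given $\omega$, the distribution of $g_k-F$ is within $O(1/H)$ of that of $g_k$. So the retained shares are distributed almost as they would be for $F=0$.

\medskip\noindent\emph{The configuration.}
We evaluate the targets by a straight-line program with initial registers $0,1,X_1,\dots,X_n$. Each target has four \emph{blocks}. Starting from $Y_0=0$, block $k$ computes $Y_k=Y_{k-1}+g_k(X)$. It builds the coefficients of $g_k$ from their binary expansions, multiplies each by its monomial, and adds the products to $Y_{k-1}$ one at a time. This takes $O(\log H)$ additions, subtractions and multiplications. We pad with dummy steps so that the number of steps does not depend on the random choices. Every register used by block $k$ is a polynomial of degree at most two in $X$ and $Y_{k-1}$, and this polynomial is determined by $g_k$. The last register is $Y_4=F(X)$.

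The configuration $P(x)$ consists of the following points, where $(\alpha,\beta)$ stands for the vector $(\alpha,\beta,1)$.
\begin{itemize}
\item The points at infinity $(1,0,0)$, $(0,1,0)$ and $(1,1,0)$.
\item The point $(\alpha,\alpha)$ for every register $\alpha$.
\item The points $(0,\alpha)$ and $(\beta,\gamma)$ for every addition or subtraction, written as $\alpha+\beta=\gamma$.
\item The points $(1,\alpha)$ and $(\beta,\gamma)$ for every multiplication $\alpha\beta=\gamma$.
\item The markers. Their coordinates are registers as well.
\end{itemize}
Each step contributes three points, which we say \emph{belong} to its block. There are $O(\log H)$ points in total. All the vectors lie in an open half-space, so $P(x)$ is projectively equivalent to an ordinary planar configuration.

\medskip\noindent\emph{The order type is constant.}
The three markers of one variable have constant orientation on $S$. Fix any other triple of point labels. For each target, choose a block to which none of the three points belongs, and omit its share. In an earlier block $k$ we have $Y_{k-1}=g_1(X)+\dots+g_{k-1}(X)$, and in a later block $k$ we have
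\[Y_{k-1}=F(X)-g_k(X)-\dots-g_4(X).\]
In both cases, only retained shares appear. So the coordinates of a point in any of these blocks are polynomials of bounded degree in $X$ and the single value $F(X)$, with coefficients determined by the retained shares. For $x\in S$, that value is either zero or a marker coordinate.

Thus a marker involves two marker coordinates, and any other point of the triple involves at most one. So for each $i$, our triple involves at most five of the six marker coordinates of $x_i$. In the expression for its determinant, replace $X$ by $r$, and replace the marker coordinates by $\xi_{ik}$ and $a_i\xi_{ik}+b_i$. Treating the entries of $\omega$ as indeterminates, we obtain a polynomial $\Delta$ of bounded degree that is determined by the retained shares. By $(**)$, for every $x\in S$ the determinant of the triple equals $\Delta(\omega')$ for some $\omega'$ within a fixed distance $C$ of $\omega$.

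If $\Delta$ is identically zero, the triple is collinear for all $x\in S$. Otherwise its orientation is constant on $S$, unless $\Delta$ has a zero within distance $C$ of $\omega$. If $\omega$ were independent of the retained shares, Lemma \ref{lemBox} would bound the probability of this exception by $O(1/H)$. The true distribution adds at most another $O(1/H)$. There are $O(\log^3H)$ triples, so for large $H$ some outcome has no exceptional triple. Fix such an outcome. Then all the configurations $P(x)$, $x\in S$, have the same order type $\chi$.

\medskip\noindent\emph{There are no other realizations.}
Take any realization of $\chi$. There is a unique projective transformation that puts $(1,0,0)$, $(0,1,0)$, $(0,0)$ and $(1,1)$ in their original positions. The point $(1,1,0)$ is then in place too, and all the remaining vectors can be scaled to have last coordinate $1$.

The point labeled $(\alpha,\alpha)$ is collinear with $(0,0)$ and $(1,1)$, so it defines a value $\alpha'$ for the register $\alpha$. A point labeled $(\alpha,\beta)$ shares a vertical line with $(\alpha,\alpha)$ and a horizontal line with $(\beta,\beta)$, so it is at $(\alpha',\beta')$. The collinearity of $(0,\alpha)$, $(\beta,\gamma)$ and $(1,1,0)$ gives $\alpha'+\beta'=\gamma'$. The collinearity of $(0,0)$, $(1,\alpha)$ and $(\beta,\gamma)$ gives $\alpha'\beta'=\gamma'$. So the registers hold exactly the values that the program computes from $X'$.

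Put $x':=X'-r$. For the target $f_j$, the point $(Y_4,Y_4)$ lies on the vertical line through the origin, so $f_j(x')=0$. The markers give $x'_i>0$. Hence $x'\in S$, and the realization is $P(x')$. The map $x\mapsto P(x)$ is polynomial, and $x'$ is a continuous, rational, projectively invariant function of the realization. This gives the homeomorphism $S\to\RS(\chi)$.

Some labels may name the same point. The order type records this, so deleting the duplicates does not change the realization space.
\end{proof}

\section{Conclusion}

Stable equivalence can be removed from the universality theorems of both Mn\"ev and Richter-Gebert. Up to homeomorphism, the realization spaces of planar order types, and of polytopes of any fixed dimension $d\ge4$, are precisely the nonempty primary sets. Neither dimension can be lowered. Collinear triples cannot be avoided in Theorem \ref{thmOrder} either, since for $k\ge4$ points in general position the realization space is an open subset of $\rr^{2k-8}$.

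Our polytopes have size linear in that of the normal form, but the constants are large. It would be interesting to find the smallest 4-polytope, or the smallest order type, whose realization space is a circle. The argument of Section \ref{secOrder} relies mainly on the fact that each orientation depends on a bounded number of points. It may therefore apply to other $\exists\rr$-complete problems in which unintended constraints are the obstacle.

\end{document}
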